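\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{remark}{Remark}

\def\N{\mathbb N}
\def\R{\mathbb R}
\def\HH{\mathbb H}
\def\EE{\mathbb E}
\def\D{\mathfrak D}
\def\W{\mathcal W}
\def\epsilon{\varepsilon}
\def\phi{\varphi}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Denominators and Hausdorff dimension]{Lower bounds on the number of denominators for continued fraction Cantor sets: the exponent $0.6939$ for $E_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\delta$ be the Hausdorff dimension of the set of reals whose continued fraction digits lie in a finite set $A$. We prove that at least $cN^{2\delta/(1+\delta)}$ integers up to $N$ are denominators of finite continued fractions with digits in $A$. If $\delta>1/2$, we prove that almost every interval $[n,n+n^\gamma]$ with $\gamma>(1-\delta)/(1+\delta)$ contains such a denominator. For the digits $1$ and $2$, where Hensley conjectured that every large integer occurs, this raises the counting exponent from $0.555$ to $0.6939$, and intervals of length $n^{0.3061}$ suffice.

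The method does not use the circle method. An initial block of digits is regarded as a direction, along which the remaining digits are projected. The projections are controlled by a bilinear inequality, uniform in the scale, for directions in a Cantor set. We prove this inequality by a convexity argument for Poisson extensions.
\end{abstract}

\maketitle

\section{Introduction}

Let $A\subset\N$ be a finite set with at least two elements. The numbers
$$
[a_1,a_2,a_3,\ldots]=\cfrac{1}{a_1+\cfrac{1}{a_2+\cdots}}
$$
with every digit in $A$ form a Cantor set $E_A$, whose Hausdorff dimension we denote by $\delta$. Its arithmetic counterpart is the set $\D_A$ of denominators, in lowest terms, of the finite continued fractions $[a_1,\ldots,a_n]$ with digits in $A$. Put $\D_A(N)=\#(\D_A\cap[1,N])$. The number of such fractions with denominator at most $N$ has order $N^{2\delta}$, so
$$
\D_A(N)\ll N^{\min(1,2\delta)},
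$$
and the basic question is how nearly this bound is attained. It is one of the main reasons for wanting to know $\delta$. The set $E_2=E_{\{1,2\}}$ has dimension $0.5312805\ldots$, a number determined to a hundred decimal places by Jenkinson \& Pollicott \cite{jp}. Since it exceeds $1/2$, Hensley \cite{hensley1996} conjectured that $\D_{\{1,2\}}$ contains all sufficiently large integers. This is a strong form of the conjecture of Zaremba \cite{zaremba}.

Much is known when $\delta$ is large. Bourgain \& Kontorovich \cite{bk} proved that $\D_{\{1,\ldots,50\}}$ has density one, Huang \cite{huang} replaced $50$ by $5$, and Kan \cite{kan2021} showed that $\D_A(N)\gg N$ whenever $\delta\ge0.7748\ldots$. Recent preprints of Shkredov \cite{shkredov} and Zhang \cite{zhang} treat every denominator, with a very large bound on the digits.

Small alphabets have proved more resistant. Hensley \cite[Thm.~3.2]{hensleybook} showed that $\D_A(N)\gg N^\delta$, which for $A=\{1,2\}$ is the exponent $0.531$. Bourgain \& Kontorovich \cite{bk} improved $\delta$ to $\delta+(2\delta-1)(1-\delta)/(5-\delta)-\epsilon$ when $\delta>1/2$, giving $0.537$, and noted that an unspecified gain is possible when $\delta\le1/2$. Kan obtained $0.550$ and later $0.555$ (see \cite{kan2022}), which is the best exponent for $\{1,2\}$ known to us.

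The problem has long been linked with projections. The sum-set argument of \cite{bk} was motivated by projection theorems, and Kontorovich \cite{kontorovich} offers Marstrand's theorem \cite{marstrand} as a heuristic for the threshold $1/2$. The difficulty is that the denominator is a single projection of the vector (denominator, numerator), and that the other projections available to us have slopes close to the null set $E_A$. Recently Orponen \& Shmerkin \cite{os} and Cohen, Shmerkin, Wang \& Zakharov \cite{cswz} showed that Marstrand's dimension estimate holds for typical directions with respect to any uniformly perfect measure.

In this paper we turn the analogy into an estimate. There are three ingredients. The first is a bilinear inequality (Corollary \ref{bilinear}) for the projections of two separated planar measures, with slopes in $E_A$. It belongs to the same circle of ideas as \cite{cswz,os}, but we need a bound with no loss as the scale tends to zero, and we prove it directly. The proof is modelled on the monotonicity method of Bennett, Carbery \& Tao \cite{bct}, and compares two nearby directions, a device also used by Wu \cite{wu}. The second ingredient is to apply this inequality at each place where two digit strings first differ, with their common initial block as the direction. This resembles the passage from bilinear to linear estimates in \cite{tvv}, and it means that no information about the distribution of the planar vectors is needed. The third ingredient is that prefixing further digits to strings with a long common initial block essentially translates the logarithms of their denominators. This takes us from a positive proportion of intervals to almost all of them.

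We prove (see Theorem \ref{counttheorem}) that for every $A$,
$$
\D_A(N)\gg N^{2\delta/(1+\delta)}.
$$
For $\delta\le1/2$ this exponent is within a factor $1+\delta$ of the upper bound $2\delta$, whereas Hensley's exponent misses it by a factor $2$. For $\delta>1/2$ we prove (see Theorem \ref{intervaltheorem}) that for any function $\omega(n)\to\infty$, the interval
$$
\big[\,n,\ n+\omega(n)\,n^{(1-\delta)/(1+\delta)}\,\big]
$$
meets $\D_A$ for all $n$ outside a set of density zero. In particular (see Theorem \ref{e2theorem}),
$$
\D_{\{1,2\}}(N)\gg N^{0.6939},
$$
and almost every interval $[n,n+n^{0.3061}]$ meets $\D_{\{1,2\}}$. We do not prove Hensley's conjecture, nor that $\D_{\{1,2\}}$ has positive density, and for large $\delta$ the results quoted above are stronger than ours.

\section{Preliminaries}

We write $b=\max A$. Unless otherwise stated, implied constants depend only on $A$.

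\subsection{Continuants}

A \emph{word} is a finite string $w=a_1\ldots a_n$ of digits from $A$, and $\tilde w$ is its reversal. Let $[w]=[a_1,\ldots,a_n]$, let $q(w)$ be the denominator of $[w]$, and let $\theta(w)=[\tilde w]$. For the empty word, $q=1$ and $[w]=\theta(w)=0$. We use the classical identities $q(\tilde w)=q(w)$ and
\begin{equation}\label{concat}
q(cw)=q(c)\,q(w)\,\big(1+\theta(c)[w]\big).
\end{equation}
In particular $q(c)q(w)\le q(cw)\le2q(c)q(w)$. For digits $a,a'$ we have
\begin{equation}\label{growth}
q(w)\le q(wa)\le(b+1)q(w),\qquad q(waa')\ge2q(w).
\end{equation}

Let $T_a(t)=1/(a+t)$ and $T_w=T_{a_1}\circ\cdots\circ T_{a_n}$. For $t\in[0,1]$ put
\begin{equation}\label{sigma}
\sigma(w,t)=-\tfrac12\log|T_w'(t)|=\log q(w)+\log(1+\theta(w)t).
\end{equation}
Then $\sigma(cw,t)=\sigma(c,T_wt)+\sigma(w,t)$, and the first two derivatives of $\sigma$ in $t$ have modulus at most $1$. The interval $T_w[0,1]$ has length at most $q(w)^{-2}$. It contains the \emph{cylinder} $E_w=T_w(E_A)$, and it contains $[w']$ for every word $w'$ beginning with $w$.

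\subsection{Hausdorff measure}

Let $B(\theta,r)=[\theta-r,\theta+r]$. The following is standard (see \cite[Ch.~5]{falconer}, \cite{mu}).

\begin{lemma}\label{measure}
There is a probability measure $\nu$ on $E_A$ such that $\nu(E_w)\asymp q(w)^{-2\delta}$ for all words $w$, and $\nu(B(\theta,r))\asymp r^\delta$ for all $\theta\in E_A$ and $0<r\le1$.
\end{lemma}

Since $\delta>0$, there is therefore $c_0\in(0,1)$ with
\begin{equation}\label{perfect}
\nu(B(\theta,c_0r))\le\tfrac12\,\nu(B(\theta,r))\qquad(\theta\in E_A,\ 0<r\le1).
\end{equation}

For $N>1$, let $\W(N)$ be the set of words $w$ such that $q(w)\ge N$, while $q(c)<N$ for every proper prefix $c$ of $w$.

\begin{lemma}\label{counting}
Each $w\in\W(N)$ has $N\le q(w)<(b+1)N$, and $\#\W(N)\asymp N^{2\delta}$. For $H\ge1$, each point of $E_A$ lies in at most two cylinders $E_w$ with $H\le q(w)<2H$, and the number of words with $q(w)\le H$ is $O(H^{2\delta})$.
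\end{lemma}
\begin{proof}
The bounds on $q(w)$ and on the overlap follow from (\ref{growth}). The cylinders of the words in $\W(N)$ partition $E_A$, so Lemma \ref{measure} gives $\#\W(N)\asymp N^{2\delta}$. Likewise there are $O(H^{2\delta})$ words with $H\le q(w)<2H$, and we sum over dyadic ranges.
\end{proof}

\subsection{Harmonic functions}

Points of the upper half-plane $\HH$ are written $z=(x,y)$, and $\nabla$, $\Delta$, $\partial^\alpha$ act in these variables. The Poisson kernel $P_y(x)=y/(\pi(x^2+y^2))$ satisfies
\begin{equation}\label{kernel}
|\nabla P_y|=\frac{P_y}{y},\qquad |\partial^\alpha P_y|\le\frac{|\alpha|!\,P_y}{y^{|\alpha|}},\qquad P_y(x-t)\le3P_y(x)\ \text{ if }|t|\le y.
\end{equation}
Let $B_z$ be the disc of radius $y/2$ centred at $z$, and let $\psi^*(z)$ be the root mean square of a function $\psi$ over $B_z$. By Harnack's inequality, a positive harmonic function $f$ on $\HH$ satisfies
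\begin{equation}\label{harnack}
f(z)/3\le f\le3f(z)\quad\text{on }B_z.
\end{equation}
By the Cauchy estimates there is an absolute constant $C$ such that every harmonic function $F$ on $\HH$ satisfies
\begin{equation}\label{cauchy}
|\partial^\alpha F(z)|\le C^{|\alpha|+1}|\alpha|!\,F^*(z)\qquad\text{if }y=1.
\end{equation}

\section{Poisson extensions, the defect, convexity}\label{poissonsection}

In this section and the next we study the projections $(s,v)\mapsto s+\theta v$ of two planar measures. Fix $\kappa>0$, intervals $V_1,V_2\subset[0,1]$ at distance at least $\kappa$ from each other, and finitely supported probability measures $\mu_i$ on $\R\times V_i$. Fix also a scale $\rho>0$ and an exponent $p=\frac12+\eta$, where $0<\eta\le\frac12$. In these two sections, implied constants may depend on $\kappa$ as well as $A$. They do not depend on $\mu_i$, $\rho$ or $\eta$.

\subsection{Poisson extensions}

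\begin{defn}
For $i=1,2$, $k\ge0$, $\theta\in\R$ and $y\ge0$, let
$$
F_{i,k}(\theta,z)=\int v^k\,P_{y+\rho}(x-s-\theta v)\,d\mu_i(s,v),
$$
and put
$$
f_i=F_{i,0},\qquad m_{i,k}=F_{i,k}/f_i,\qquad u_i=\nabla\log f_i,\qquad G=(f_1f_2)^p.
$$
Let $D=u_1-u_2$. The \emph{oscillation} $U\ge0$ and the \emph{defect} $\Gamma\ge0$ are given by
$$
U^2=|u_1|^2+|u_2|^2,\qquad \Gamma^2=|D|^2+\sum_{i=1}^2\sum_{k\ge1}2^{-k}|\nabla m_{i,k}|^2.
$$
\end{defn}

The functions $F_{i,k}$ are harmonic in $z$, and $m_{i,k}\in[0,1]$, $m_{i,1}\in V_i$. By (\ref{kernel}) we have $|u_i|\le(y+\rho)^{-1}$, and the derivatives of $\log f_i$ and $m_{i,k}$ of order $j\in\{1,2\}$ are $O((y+\rho)^{-j})$, uniformly in $k$. Thus $U,\Gamma\ll(y+\rho)^{-1}$. Since $f_i\le(y+\rho)^{-1}$ and $\int\sqrt{f_1f_2}\,dx\le1$,
\begin{equation}\label{trivial}
\int_\R G\,dx\le(y+\rho)^{-2\eta}.
\end{equation}
Our aim is to bound the $\nu$-average of the left side at $y=0$, independently of $\rho$. We write
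$$
\av{\psi}=\int_{E_A}\int_\HH\psi\,G\,y\,dx\,dy\,d\nu(\theta).
$$
By (\ref{trivial}) this converges absolutely whenever $\psi=O((y+\rho)^{-2})$. In particular $\av{U^2}$ and $\av{\Gamma^2}$ are finite.

\subsection{Convexity}

\begin{lemma}\label{convexity}
We have
$$
\frac9{10}\int_{E_A}\int_\R G(\theta,x,0)\,dx\,d\nu(\theta)\le4\eta\,\av{U^2}-\frac1{20}\av{\Gamma^2}.
$$
\end{lemma}
\begin{proof}
Put $S=u_1+u_2$, so that $2U^2=|S|^2+|D|^2$. Since $\Delta\log f_i=-|u_i|^2$,
$$
\Delta G=G\,(p^2|S|^2-pU^2)=pG\,\big(\eta|S|^2-\tfrac12|D|^2\big).
$$
Let $m=m_{i,k}$. As $f_i$ and $f_im$ are harmonic, $\Delta m=-2u_i\cdot\nabla m$. With $w_i=pS-u_i$ this gives
\begin{align*}
\Delta(Gm^2)&=m^2\Delta G+G\,\big(2|\nabla m|^2+4m\,w_i\cdot\nabla m\big)\\
&\ge m^2\Delta G+G\,\big(|\nabla m|^2-4|w_i|^2\big).
\end{align*}
Here $w_1=\eta S-D/2$ and $w_2=\eta S+D/2$, so $|w_1|^2+|w_2|^2=2\eta^2|S|^2+\frac12|D|^2$. Now define
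$$
\Psi=G\,\Big(1-\frac1{20}\sum_{i=1}^2\sum_{k\ge1}2^{-k}m_{i,k}^2\Big).
$$
The bracket lies in $[\frac9{10},1]$, and $\frac12\le p\le1$. Hence
\begin{align*}
\frac{\Delta\Psi}{G}&\le\eta|S|^2-\frac9{40}|D|^2-\frac1{20}\Big(\Gamma^2-|D|^2-8\eta^2|S|^2-2|D|^2\Big)\\
&\le2\eta|S|^2-\frac1{20}\Gamma^2\le4\eta U^2-\frac1{20}\Gamma^2.
\end{align*}

Fix $\theta$ and let $I(y)=\int\Psi\,dx$. The derivatives of $\Psi$ of order $j\le2$ are $O(G\,(y+\rho)^{-j})$. So we may differentiate under the integral, $\int\partial_x^2\Psi\,dx=0$, and $I''(y)=\int\Delta\Psi\,dx$. By (\ref{trivial}), both $I(y)$ and $yI'(y)$ tend to $0$ as $y\to\infty$. Therefore $I(0)=\int_0^\infty yI''(y)\,dy$. Integrating in $\theta$ and using $\Psi\ge\frac9{10}G$ completes the proof.
\end{proof}

We must now bound the oscillation by the defect. The first step is an inequality of Hardy type.

\begin{lemma}\label{hardy}
We have $\av{U^2}\ll\av{|D|^2}+\av{y^2|\partial_xu_1|^2}$.
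\end{lemma}
\begin{proof}
Write $u=u_1=(\alpha,\beta)$, and let $D_2$ be the second component of $D$. Then $\partial_y\alpha=\partial_x\beta$ and $\partial_y\beta=-|u|^2-\partial_x\alpha$, so
$$
\partial_y|u|^2\ge-2\beta|u|^2-2|u||\partial_xu|.
$$
Also $\partial_yG=pG\,(2\beta-D_2)$. Since $y|u|\le1$ and $0\le2-2p\le1$,
\begin{align*}
\partial_y\big(y^2G|u|^2\big)&\ge yG\,\Big(|u|^2\big(2-(2-2p)y\beta-pyD_2\big)-2y|u||\partial_xu|\Big)\\
&\ge yG\,\Big(|u|^2-|u||D|-2y|u||\partial_xu|\Big).
\end{align*}
The function $y^2G|u|^2$ vanishes at $y=0$ and tends to $0$ as $y\to\infty$. Integrating in $y$, $x$ and $\theta$, and applying the Cauchy--Schwarz inequality, we get
$$
\av{|u|^2}^{1/2}\le\av{|D|^2}^{1/2}+2\av{y^2|\partial_xu|^2}^{1/2}.
$$
Finally $|u_2|\le|u|+|D|$.
\end{proof}

\section{Bilinear bounds}

As $\theta$ varies, $f_1$ and $f_2$ move at different speeds. So if $f_1/f_2$ is nearly constant for two nearby values of $\theta$, then $u_1$ must be nearly constant. The next lemma makes this precise.

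\begin{lemma}\label{local}
There is an absolute constant $\tau_0\in(0,1)$ such that for $\theta\in\R$, $z\in\HH$ and $0<|t|\le\tau_0y$,
$$
y\,|\partial_xu_1(\theta,z)|\ll\frac y{|t|}\Big(|D(\theta,z)|+|D(\theta+t,z)|\Big)+\Gamma^*(\theta,z)+\frac{|t|}y\,U^*(\theta,z).
$$
\end{lemma}
\begin{proof}
Dilating $x,y,s,\theta,t,\rho$ by a common factor multiplies the two sides by the same number. Multiplying $\mu_i$ by a positive constant changes neither side. We may therefore suppose that $y=1$ and $f_1(\theta,z)=f_2(\theta,z)=1$. Functions are evaluated at $(\theta,z)$ unless otherwise indicated. Put $Z=U^*+\Gamma^*$, and note that $Z\ll1$.

On $B_z$ we have $\nabla F_{i,k}=f_i\,(m_{i,k}u_i+\nabla m_{i,k})$, which by (\ref{harnack}) has modulus at most $3(U+2^{k/2}\Gamma)$. Applying (\ref{cauchy}) to the components of $\nabla F_{i,k}$ gives, with $C_1$ absolute,
\begin{equation}\label{derivs}
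|\partial^\alpha F_{i,k}|\le C_1^{|\alpha|}\,|\alpha|!\,2^{k/2}Z\qquad(|\alpha|\ge1,\ k\ge0).
\end{equation}
By (\ref{kernel}), the Taylor expansion
$$
f_i(\theta+t,\cdot)=\sum_{k\ge0}\frac{(-t)^k}{k!}\,\partial_x^kF_{i,k}(\theta,\cdot)
$$
is valid near $z$ for $|t|<1$, and may be differentiated term by term. If $\tau_0$ is small, (\ref{derivs}) yields
\begin{align*}
f_i(\theta+t,z)&=1-t\,\partial_xF_{i,1}+O(t^2Z),\\
\nabla f_i(\theta+t,z)&=\nabla f_i-t\,\nabla\partial_xF_{i,1}+O(t^2Z).
\end{align*}
The derivatives appearing on the right are all $O(Z)$, so division gives
\begin{equation}\label{transport}
u_i(\theta+t,z)=u_i-t\,\nabla\big(\partial_xF_{i,1}/f_i\big)+O(t^2Z).
\end{equation}

Let $v_i\in V_i$ be the mean of $m_{i,1}$ over $B_z$. The function
$$
\phi_i=F_{i,1}-v_if_i=f_i\,(m_{i,1}-v_i)
$$
is harmonic, and $\phi_i^*\ll\Gamma^*$ by (\ref{harnack}) and the Poincar\'e inequality on $B_z$. By (\ref{cauchy}) its derivatives of order at most two at $z$ are $O(\Gamma^*)$. Hence
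\begin{equation}\label{speed}
\nabla\big(\partial_xF_{i,1}/f_i\big)=v_i\,\partial_xu_i+O(\Gamma^*).
\end{equation}

Similarly, $h=f_1/f_2$ takes values in $[1/9,9]$ on $B_z$, where $|\nabla h|\le9|D|$. If $\bar h$ is its mean, then $\phi=f_1-\bar hf_2$ is harmonic and $\phi^*\ll\Gamma^*$. So the first and second derivatives of $h=\bar h+\phi/f_2$ at $z$ are $O(\Gamma^*)$, and
\begin{equation}\label{ratio}
\partial_xu_1-\partial_xu_2=\partial_x\nabla\log h=O(\Gamma^*).
\end{equation}

Combining (\ref{transport}), (\ref{speed}) and (\ref{ratio}),
$$
D(\theta+t,z)-D(\theta,z)=-t\,(v_1-v_2)\,\partial_xu_1+O\big(|t|\Gamma^*+t^2Z\big).
$$
Since $|v_1-v_2|\ge\kappa$, the lemma follows.
\end{proof}

By (\ref{perfect}), suitable values of $t$ are available at every scale without leaving $E_A$.

\begin{lemma}\label{korn}
We have $\av{U^2}\ll\av{\Gamma^2}+1/\eta$.
\end{lemma}
\begin{proof}
Let $0<\tau\le\tau_0$, let $z\in\HH$ have $y\le1$, and put $r=\tau y$. For $\theta\in E_A$, the points $\theta'$ with $c_0r<|\theta'-\theta|\le r$ carry at least half of the measure of $B(\theta,r)$. Squaring Lemma \ref{local} and averaging over these points gives
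\begin{multline*}
y^2|\partial_xu_1(\theta,z)|^2\ll\tau^{-2}|D(\theta,z)|^2+\frac{\tau^{-2}}{\nu(B(\theta,r))}\int_{B(\theta,r)}|D(\theta',z)|^2\,d\nu(\theta')\\
+\Gamma^*(\theta,z)^2+\tau^2U^*(\theta,z)^2,
\end{multline*}
with a constant independent of $\tau$. We multiply by $yG(\theta,z)$ and integrate, using two observations.

First, $G(\theta,z)\le9G(\theta',z)$ for $|\theta-\theta'|\le r$, by (\ref{kernel}), and
$$
\int_{B(\theta',r)}\frac{d\nu(\theta)}{\nu(B(\theta,r))}\le2.
$$
Indeed, if $\theta$ lies in one of the two halves of $B(\theta',r)$, then $B(\theta,r)$ contains that half.

Secondly, $\av{(\psi^*)^2}\ll\av{\psi^2}$ for any $\psi$. This follows from Fubini's theorem: if $z'=(x',y')\in B_z$ then $y\asymp y'$ and $G(\theta,z)\le9G(\theta,z')$ by (\ref{harnack}), while the set of $z$ with $z'\in B_z$ has area $O(y'^2)$.

Thus the region $y\le1$ contributes $O(\tau^{-2}\av{\Gamma^2}+\tau^2\av{U^2})$ to $\av{y^2|\partial_xu_1|^2}$. By (\ref{trivial}), the region $y>1$ contributes $O(\int_1^\infty y^{-1-2\eta}\,dy)=O(1/\eta)$. Lemma \ref{hardy} now gives
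$$
\av{U^2}\ll\tau^{-2}\av{\Gamma^2}+\tau^2\av{U^2}+1/\eta.
$$
As $\av{U^2}$ is finite, the middle term can be absorbed by fixing $\tau$ sufficiently small.
\end{proof}

\begin{prop}\label{slopes}
There is $p\in(\frac12,1]$, depending only on $A$ and $\kappa$, such that
$$
\int_{E_A}\int_\R G(\theta,x,0)\,dx\,d\nu(\theta)\ll1.
$$
\end{prop}
\begin{proof}
Let $C\ge1$ be the constant in Lemma \ref{korn}, which is independent of $\eta$, and take $\eta=1/(80C)$. The right side in Lemma \ref{convexity} is then at most $4C$.
\end{proof}

For a finitely supported positive measure $\mu$ on $[0,1]^2$, with total mass $|\mu|$, write
$$
f_\mu(\theta,x)=\int P_\rho(x-s-\theta v)\,d\mu(s,v).
$$

\begin{cor}\label{bilinear}
For each $\kappa>0$ there is $p\in(\frac12,1]$, depending only on $A$ and $\kappa$, with the following property. If $\mu,\mu'$ are finitely supported positive measures on $[0,1]^2$ whose supports are at distance at least $\kappa$, then uniformly in $\rho>0$,
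$$
\int_{E_A}\int_\R(f_\mu f_{\mu'})^p\,dx\,d\nu(\theta)\ll\big(|\mu|\,|\mu'|\big)^p.
$$
\end{cor}
\begin{proof}
Take $p$ from Proposition \ref{slopes}, with $\kappa/5$ in place of $\kappa$. Divide $[0,1]^2$ into $O(1)$ squares of side at most $\kappa/20$. Since $t\mapsto t^p$ is subadditive, we may assume that each measure is supported in one square. We may also assume that both have mass $1$. Choose points $(s,v)$ and $(s',v')$ in the two supports.

If $|v-v'|\ge3\kappa/10$, the second coordinates of the two squares are at distance at least $\kappa/5$, and Proposition \ref{slopes} applies.

Otherwise $|s-s'|\ge7\kappa/10$, and for every $\theta\in[0,1]$ the projections of the two squares are at distance at least $\kappa/5$. At each $x$, one of $f_\mu,f_{\mu'}$ is then $O(\rho)$ and the other is at most $1/\rho$. So $f_\mu f_{\mu'}\ll1$, and $\int(f_\mu f_{\mu'})^p\,dx\ll\int\sqrt{f_\mu f_{\mu'}}\,dx\le1$.
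\end{proof}

\section{Counting denominators}\label{countsection}

Let $N$ be large, let $N^{(1-\delta)/(1+\delta)}\le L\le N/2$, and put
$$
\rho=L/N,\qquad H_0=\rho^{-1/2}.
$$
Thus $1<H_0<N$, and
\begin{equation}\label{range}
N^{2\delta}\rho^{1+\delta}\ge1.
\end{equation}
The letter $J$ ranges over the intervals $[jL,(j+1)L)$ with $j\ge0$ an integer.

\begin{defn}
For a word $c$, let $R(c,J)$ be the number of words $w\in\W(N)$ which begin with $c$ (possibly $w=c$) and satisfy $q(w)\in J$.
\end{defn}

We first estimate how often two words which branch immediately after $c$ have denominators in the same interval.

\begin{lemma}\label{branch}
There is $p\in(\frac12,1]$, depending only on $A$, such that if $H\ge H_0$, $M=N/H>4b$, and $a,a'$ are distinct digits, then
$$
\sum_{H\le q(c)<2H}\ \sum_J\big(R(ca,J)\,R(ca',J)\big)^p\ll N^{2\delta}\big(\rho M^{2\delta}\big)^{2p-1}.
$$
\end{lemma}
\begin{proof}
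If $H\le q(c)<2H$ and $cw\in\W(N)$, then (\ref{concat}) gives
\begin{equation}\label{suffix}
M/4<q(w)<(b+1)M.
\end{equation}
To each word $w$ satisfying (\ref{suffix}) attach the point
$$
(s_w,v_w)=\frac{q(w)}{(b+1)M}\,\big(1,[w]\big)\in[0,1]^2.
$$
Let $\mu_a$ be the sum of the unit masses at these points, over the words $w$ which begin with $a$. This measure does not depend on $c$, and $|\mu_a|\ll M^{2\delta}$ by Lemma \ref{counting}.

Since $q(w)>b$, each such word has at least two digits. So if $w$ begins with $a$, then $s_w/v_w=1/[w]$ lies in $[a+\frac1{b+1},a+1]$. Moreover $v_w\ge1/(4(b+1)^2)$, and $s/v$ is a Lipschitz function on the part of $[0,1]^2$ where this inequality holds. Hence the supports of $\mu_a$ and $\mu_{a'}$ are at distance at least some $\kappa>0$ depending only on $b$. Let $p$ be given by Corollary \ref{bilinear}.

Fix $c$. By (\ref{concat}), $q(cw)\in J$ if and only if $s_w+\theta(c)v_w$ lies in the interval
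$$
J_c=\frac{J}{(b+1)Mq(c)}.
$$
As $J$ varies these intervals are disjoint, with common length between $\rho/(2b+2)$ and $\rho$. If $\theta\in E_{\tilde c}$, then $|\theta-\theta(c)|\le q(c)^{-2}\le\rho$. Therefore, for $x\in J_c$, each word $cw$ counted by $R(ca,J)$ has $|x-s_w-\theta v_w|\le2\rho$. It follows that
$$
R(ca,J)\le5\pi\rho\,f_{\mu_a}(\theta,x)\qquad(\theta\in E_{\tilde c},\ x\in J_c),
$$
and similarly for $a'$. Average over $x\in J_c$ and over $\theta\in E_{\tilde c}$, where $\nu(E_{\tilde c})\gg H^{-2\delta}$, and sum over $J$. This gives
$$
\sum_J\big(R(ca,J)R(ca',J)\big)^p\ll H^{2\delta}\rho^{2p-1}\int_{E_{\tilde c}}\int_\R(f_{\mu_a}f_{\mu_{a'}})^p\,dx\,d\nu(\theta).
$$
Since $q(\tilde c)=q(c)$, Lemma \ref{counting} shows that the cylinders $E_{\tilde c}$ cover each point at most twice. By Corollary \ref{bilinear}, the sum over $c$ is
$$
\ll H^{2\delta}\rho^{2p-1}M^{4\delta p}=N^{2\delta}\big(\rho M^{2\delta}\big)^{2p-1}.\qedhere
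$$
\end{proof}

\begin{prop}\label{moment}
With $p$ as in Lemma \ref{branch},
$$
\sum_{c\in\W(H_0)}\sum_JR(c,J)^{2p}\ll N^{2\delta}\big(N^{2\delta}\rho^{1+\delta}\big)^{2p-1}.
$$
\end{prop}
\begin{proof}
If $q(c)<N$, then $R(c,J)=\sum_{a\in A}R(ca,J)$. Squaring, and using the subadditivity of $t\mapsto t^p$,
$$
R(c,J)^{2p}\le\sum_aR(ca,J)^{2p}+\sum_{a\ne a'}\big(R(ca,J)R(ca',J)\big)^p.
$$
Start from the words of $\W(H_0)$, and apply this repeatedly until the words of $\W(N)$ are reached. Each $w\in\W(N)$ is reached once, and $\sum_JR(w,J)^{2p}=1$. So the sum to be estimated is at most
$$
\#\W(N)+\sum_{H_0\le q(c)<N}\ \sum_{a\ne a'}\sum_J\big(R(ca,J)R(ca',J)\big)^p.
$$
Divide the words $c$ into ranges $H\le q(c)<2H$, where $H=2^jH_0$.

Consider first the ranges with $N/H\le4b$. Together they contain $O(N^{2\delta})$ words $c$. Each of these has $O(1)$ extensions in $\W(N)$, by (\ref{concat}), so the total contribution is $O(N^{2\delta})$.

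For the other ranges, the bounds of Lemma \ref{branch} decrease geometrically in $j$, because $2p>1$. Their sum is
$$
\ll N^{2\delta}\big(\rho\,(N/H_0)^{2\delta}\big)^{2p-1}=N^{2\delta}\big(N^{2\delta}\rho^{1+\delta}\big)^{2p-1}.
$$
By (\ref{range}) this also accounts for the terms $O(N^{2\delta})$.
\end{proof}

\begin{cor}\label{pairs}
The number of pairs $(c,J)$ with $c\in\W(H_0)$ and $R(c,J)>0$ is $\gg\rho^{-1-\delta}$.
\end{cor}
\begin{proof}
Let $n$ be this number. The sum of $R(c,J)$ over all these pairs is $\#\W(N)\gg N^{2\delta}$. By H\"older's inequality and Proposition \ref{moment},
$$
N^{4\delta p}\ll n^{2p-1}N^{2\delta}\big(N^{2\delta}\rho^{1+\delta}\big)^{2p-1}=N^{4\delta p}\big(n\rho^{1+\delta}\big)^{2p-1}.\qedhere
$$
\end{proof}

\begin{theorem}\label{counttheorem}
Let $A\subset\N$ be finite, with at least two elements, and let $\delta=\dim(E_A)$. There is $c_A>0$ such that, for all sufficiently large $N$ and all $L$ with $N^{(1-\delta)/(1+\delta)}\le L\le N$, at least $c_AN/L$ of the intervals $[jL,(j+1)L)$ meet $\D_A\cap[1,N]$. In particular,
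$$
\D_A(N)\ge c_A\,N^{2\delta/(1+\delta)}.
$$
\end{theorem}
\begin{proof}
The assertion is trivial if $L>N/(2b+2)$. Otherwise apply Corollary \ref{pairs} with $N/(b+1)$ in place of $N$, so that all the denominators concerned are less than $N$, and $\rho\asymp L/N$. There are $O(H_0^{2\delta})=O(\rho^{-\delta})$ words in $\W(H_0)$. Hence for one of them there are $\gg1/\rho$ intervals $J$ with $R(c,J)>0$. The last assertion is the case $L=N^{(1-\delta)/(1+\delta)}$.
\end{proof}

\begin{remark}\label{loss}
The exponent comes from a balance. To specify a direction with accuracy $\rho$ we use an initial block with denominator about $\rho^{-1/2}$. There remain about $N^{2\delta}\rho^\delta$ ways to complete the word, and these can occupy $1/\rho$ intervals only if (\ref{range}) holds. All the denominators found above share a single initial block. To approach the exponent $\min(1,2\delta)$ by this route, one would need to show that different initial blocks usually give different denominators.
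\end{remark}

\section{Almost all short intervals}

In this section $\delta>1/2$. By (\ref{concat}) and (\ref{sigma}),
\begin{equation}\label{translate}
\log q(gw)=\log q(w)+\sigma(g,[w]).
\end{equation}
So if $[w]$ is known accurately, prefixing $g$ acts on $\log q(w)$ as a translation. We show that these translations spread a set of positive measure over nearly all of an interval.

\subsection{Density of the translations}

\begin{lemma}\label{dense}
For each $\epsilon>0$ there is $\Lambda_0$ such that, for all $\zeta\ge\Lambda_0$ and $t\in[0,1]$, some word $h$ satisfies $|\sigma(h,t)-\zeta|\le\epsilon$.
\end{lemma}
\begin{proof}
To a non-empty word $w=a_1\ldots a_n$ attach the product of the matrices $\left(\begin{smallmatrix}0&1\\1&a_j\end{smallmatrix}\right)$. Distinct words give distinct matrices. The spectral radius $\lambda(w)\asymp q(w)$ is an irrational unit in a real quadratic field, and $\log\lambda(w)=\sigma(w,t_w)$, where $t_w\in[0,1]$ is the fixed point of $T_w$.

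Suppose that the numbers $\log\lambda(w)$ were all rational multiples of each other. Then the $\lambda(w)$ would lie in one field, and be powers of its fundamental unit. So the words of $\W(N)$ would have only $O(1)$ different traces. Given the trace, there are $O(N)$ choices for the diagonal entries. The determinant is $\pm1$, so the divisor bound leaves $N^{o(1)}$ choices for the two other entries, which are positive. This contradicts $\#\W(N)\gg N^{2\delta}$. Hence there are words $w_1,w_2$ for which $\log\lambda(w_1)/\log\lambda(w_2)$ is irrational.

The iterates of $T_w$ converge exponentially fast to $t_w$. So $\sigma(w^k,t)-k\log\lambda(w)$ converges uniformly on $[0,1]$ to a continuous function $\chi_w(t)$. Therefore, uniformly in $t$ as $j,k\to\infty$,
$$
\sigma(w_1^jw_2^k,t)=j\log\lambda(w_1)+k\log\lambda(w_2)+\chi_{w_1}(t_{w_2})+\chi_{w_2}(t)+o(1).
$$
For any $j_0$, the numbers $j\log\lambda(w_1)+k\log\lambda(w_2)$ with $j,k\ge j_0$ are $\epsilon/2$-dense in some half-line. The lemma follows.
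\end{proof}

\subsection{A covering estimate}

Put $X_0=\log(2b+4)$. We write $|F|$ for the Lebesgue measure of $F\subset\R$, and $|\mathcal E|$ for the product of $\nu$ and Lebesgue measure, applied to $\mathcal E\subset E_A\times\R$.

\begin{prop}\label{cover}
For each $\epsilon>0$ there is $\Lambda>0$ with the following property. If $\mathcal E\subset E_A\times[0,X_0]$ and $F\subset[\Lambda,\Lambda+1]$ are Borel sets, and
$$
X+\sigma(g,x)\notin F\quad\text{for all }(x,X)\in\mathcal E\text{ and all words }g,
$$
then $|\mathcal E|\,|F|^2\le\epsilon$.
\end{prop}
\begin{proof}
Let $K$ be large. We construct a random word $g=he$, and write $\EE$ for expectation. Choose $\tilde e\in\W(K)$ with probability $\nu(E_{\tilde e})$. Independently, choose $\zeta$ uniformly in $[\Lambda-X_0-1,\Lambda+1]$. If $\Lambda$ is large in terms of $K$, Lemma \ref{dense} provides a word $h$ with
$$
|\sigma(h,[e])+\log q(e)-\zeta|\le K^{-2},
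$$
and we take the first such word in a fixed enumeration. Since $|T_ex-[e]|\le K^{-2}$,
\begin{equation}\label{shift}
\sigma(g,x)=\zeta+\log(1+\theta(e)x)+O(K^{-2})\qquad(x\in[0,1]).
\end{equation}
Also $\theta(g)$ is within $K^{-2}$ of every point of $E_{\tilde e}$. So by Lemma \ref{measure}, $\theta(g)$ lies in a given interval of length $r\ge K^{-2}$ with probability $O(r^\delta)$.

We claim that
\begin{equation}\label{high}
\int_{E_A}\big|\EE\,e^{i\xi\sigma(g,x)}\big|^2\,d\nu(x)\ll K^{-(2\delta-1)/3}\qquad(|\xi|\ge K).
\end{equation}
We may assume $\xi>0$. Put $k=K^{1/3}$ and $\ell=k/\xi$, and cover $E_A$ by $O(\ell^{-\delta})$ intervals $I\subset[0,1]$ of length $\ell$. Fix $I$ and $x_0\in I$, and let $\lambda_g=\theta(g)/(1+\theta(g)x_0)\in[0,1]$, which is a bi-Lipschitz function of $\theta(g)$. As $\xi\ell^2\le1/k$, on $I$ we have
$$
\EE\,e^{i\xi\sigma(g,x)}=\Theta(x)+O(1/k),\qquad\Theta(x)=\EE\,\alpha_g\,e^{i\xi\lambda_g(x-x_0)},
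$$
where $\alpha_g=e^{i\xi\sigma(g,x_0)}$. Let $\chi(t)=2(\sin(t/2)/(t/2))^2$. This is at least $1$ on $[-2,2]$, and its Fourier transform is supported in $[-1,1]$. Expanding the square, with $g'$ an independent copy of $g$,
$$
\int_{B(x_0,2\ell)}|\Theta|^2\,dx\le\int_\R|\Theta(x)|^2\chi\Big(\frac{x-x_0}\ell\Big)dx\ll\ell\;\mathrm{Prob}\big(|\lambda_g-\lambda_{g'}|\le1/k\big)\ll\ell k^{-\delta}.
$$
The same bound holds for $\Theta'/\xi$, whose coefficients $i\lambda_g\alpha_g$ also have modulus at most $1$. Now integrate the Sobolev inequality
$$
|\Theta(x)|^2\ll\xi\int_{B(x,1/\xi)}\big(|\Theta|^2+|\Theta'/\xi|^2\big)
$$
over $x\in I$ with respect to $\nu$. Intervals of length $2/\xi$ have $\nu$-measure $O(\xi^{-\delta})$, and $1/\xi\le\ell$, so $\int_I|\Theta|^2\,d\nu\ll\xi^{1-\delta}\ell k^{-\delta}$. Summing over $I$ gives $O((\xi\ell)^{1-\delta}k^{-\delta})=O(k^{1-2\delta})$. The error $O(1/k)$ contributes less, and (\ref{high}) is proved.

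Fix an even Schwartz function $\phi$ whose Fourier transform $\int\phi(t)e^{-i\xi t}\,dt$ takes values in $[0,1]$ and equals $1$ on $[-1,1]$. Put $\phi_K(t)=K\phi(Kt)$, and write
$$
1_F=F_1+F_2,\qquad F_1=1_F*\phi_K.
$$
Then $\|F_2\|_2\le1$, and the Fourier transform of $F_2$ vanishes on $[-K,K]$. By Plancherel's theorem and (\ref{high}),
\begin{equation}\label{f2}
\int_{E_A}\int_\R\big|\EE\,F_2(X+\sigma(g,x))\big|^2\,dX\,d\nu(x)\ll K^{-(2\delta-1)/3}.
\end{equation}

Now let $(x,X)\in\mathcal E$. Given $e$, the quantity $X+\zeta+\log(1+\theta(e)x)$ is uniformly distributed on an interval $I'$ of length $X_0+2$ which contains $[\Lambda,\Lambda+1]$. Since $\|1_{I'}*\phi_K-1_{I'}\|_1\ll1/K$, we have $\int_{I'}F_1=|F|+O(1/K)$. Since $F_1$ has Lipschitz constant $O(K)$, (\ref{shift}) gives
$$
\EE\,F_1(X+\sigma(g,x))=\frac{|F|}{X_0+2}+O(1/K).
$$
By hypothesis $F_1+F_2$ vanishes at $X+\sigma(g,x)$, so $|F|\ll|\EE\,F_2(X+\sigma(g,x))|+1/K$. Squaring, integrating over $\mathcal E$ and using (\ref{f2}), we obtain $|\mathcal E|\,|F|^2\ll K^{-(2\delta-1)/3}$. It remains to take $K$ large.
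\end{proof}

\subsection{Short intervals}

\begin{theorem}\label{intervaltheorem}
Let $A\subset\N$ be finite, with $\delta=\dim(E_A)>1/2$, and let $\omega(n)\to\infty$. The set of $n\in\N$ for which
$$
\big[\,n,\ n+\omega(n)\,n^{(1-\delta)/(1+\delta)}\,\big]\cap\D_A=\emptyset
$$
has density zero.
\end{theorem}
\begin{proof}
Let $\epsilon>0$, and take $\Lambda$ from Proposition \ref{cover}. For large $N_1$, use the notation of \S\ref{countsection} with
$$
N=2e^{-\Lambda}N_1,\qquad L=N^{(1-\delta)/(1+\delta)}.
$$
Let $\mathcal E$ be the union of the sets $E_c\times\{X:\frac N2e^X\in J\}$ over the pairs $(c,J)$ of Corollary \ref{pairs}. Each such $J$ is contained in $[N/2,(b+2)N]$, so $\mathcal E\subset E_A\times[0,X_0]$. The sets in the union are disjoint, and each has measure $\gg H_0^{-2\delta}\rho=\rho^{1+\delta}$. Hence $|\mathcal E|\gg1$, with a constant depending only on $A$.

Let $(x,X)\in\mathcal E$ come from the pair $(c,J)$, and choose a word $w$ counted by $R(c,J)$. Then
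$$
|\log(2q(w)/N)-X|\le2\rho,\qquad|[w]-x|\le q(c)^{-2}\le\rho.
$$
By (\ref{translate}), for every word $g$,
$$
\big|\log(2q(gw)/N)-X-\sigma(g,x)\big|\le3\rho.
$$
So Proposition \ref{cover} applies to the set $F$ of points in $[\Lambda,\Lambda+1]$ whose distance from $\{\log(2d/N):d\in\D_A\}$ exceeds $3\rho$. It gives $|F|\ll\sqrt\epsilon$.

The map $X\mapsto\frac N2e^X$ sends $[\Lambda,\Lambda+1]$ onto $[N_1,eN_1]$. Thus there is $C_\epsilon$, independent of $N_1$, such that outside a set of measure $O(\sqrt\epsilon\,N_1)$, every point of $[N_1,eN_1]$ is within
$$
L_1=C_\epsilon N_1^{(1-\delta)/(1+\delta)}
$$
of $\D_A$. Suppose $N_1$ is large and the integer $n\in[N_1,2N_1]$ belongs to the set in the statement. Then $[n,n+2L_1+1]$ does not meet $\D_A$, so the interval $(n+L_1,n+L_1+1)$ lies in the exceptional set just described. These intervals are disjoint, so there are $O(\sqrt\epsilon\,N_1)$ such $n$. Summing over dyadic ranges and letting $\epsilon\to0$ proves the theorem.
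\end{proof}

\section{The denominators for $E_2$}

We now take $A=\{1,2\}$. By \cite[Thm.~1]{jp},
$$
\delta=\dim(E_2)=0.53128050627720514162\ldots,
$$
so that
$$
\frac{2\delta}{1+\delta}=0.69390357\ldots,\qquad\frac{1-\delta}{1+\delta}=0.30609642\ldots.
$$

\begin{theorem}\label{e2theorem}
For all sufficiently large $N$, at least $N^{0.6939}$ integers up to $N$ are denominators of continued fractions with digits $1$ and $2$. For all $n$ outside a set of density zero, the interval $[n,n+n^{0.3061}]$ contains such a denominator.
\end{theorem}
\begin{proof}
We have $\delta>1/2$, $2\delta/(1+\delta)>0.6939$ and $(1-\delta)/(1+\delta)<0.3061$. Apply Theorems \ref{counttheorem} and \ref{intervaltheorem}.
\end{proof}

\begin{table}[ht]
\begin{tabular}{|l|l|}
\hline
Source & Exponent\\
\hline
Hensley \cite{hensleybook} & $0.531$\\
Bourgain \& Kontorovich \cite{bk} & $0.537$\\
Kan \cite{kan2022} & $0.555$\\
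Theorem \ref{e2theorem} & $0.6939$\\
Conjectured by Hensley \cite{hensley1996} & $1$\\
\hline
\end{tabular}
\medskip
\caption{Exponents $\gamma$ in the bound $\D_{\{1,2\}}(N)\gg N^\gamma$}
\end{table}

\end{document}
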